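\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bT}{\mathbf T}
\newcommand{\calX}{\mathcal X}
\newcommand{\calO}{\mathcal O}
\newcommand{\calT}{\mathcal T}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Tw}{Tw}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
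\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Twists, Units, and Integral Points]
{Twists, Units, \\ and Integral Points of Hitchin Components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Hitchin component of a closed surface of genus at least three, in any split simple Lie group, contains a dense set of representations with values in one fixed $S$-arithmetic lattice. For $\SL(3,\R)$ the result is optimal: the representations with entries in a ring $R$ of real algebraic numbers are dense exactly when $R\neq\Z$. Over fields of large degree several Galois conjugates can be prescribed at once. The proof rests on the transitivity of twist flows, which we establish for all split groups, and on a transcendence theorem applied to units of maximal tori.
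\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $\Sigma$ be a closed oriented surface of genus $g\geq3$, let $\Gamma=\pi_1(\Sigma)$, and let $G$ be a split simple real Lie group. A representation $\Gamma\to G$ is \emph{Hitchin} if it can be deformed to the composition of a discrete faithful representation in $\SL(2,\R)$ with a principal homomorphism $\SL(2,\R)\to G$. Hitchin representations are discrete and faithful \cite{Lab06,FG06}, and each connected component $\calX(\Gamma,G)$ of the space of their conjugacy classes is a cell \cite{Hit92}.

Arithmetic enters the study of these spaces in two ways. Integral Hitchin representations give thin subgroups of lattices \cite{LRT11,LT24,Zsh,Aud}. They also give points at infinity: Burger, Iozzi, Parreau and Pozzetti \cite{BIPP} show that the integral family of \cite{LRT11} converges to a point of positive systole in the Weyl chamber length boundary. These constructions produce special families, and one would like to know how much of the Hitchin component, and of its boundary, is accounted for by the subgroups of one lattice.

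For a lattice in $G$ itself one only obtains a discrete set. We prove in this paper that for suitable irreducible lattices in products with a factor $G$ one obtains a dense set. The surface stays fixed throughout, and no passage to finite covers is involved.

\subsection{Integral points}
We begin with the case of $\SL(n,\R)$, $n$ odd, where the lattice can be taken to be the obvious one.

\begin{Theorem}\label{thm:SL}
\begin{enumerate}
\item Let $R$ be a subring of the field of real algebraic numbers. The Hitchin representations with values in $\SL(3,R)$ are dense in $\calX(\Gamma,\SL(3,\R))$ if and only if $R\neq\Z$.
\item Let $n\geq3$ be odd. Let $R$ be either $\Z[1/N]$, where $N$ has at least $n-2$ distinct prime factors, or an order in a number field $K\subset\R$ with at least $n-1$ Archimedean places. Then the Hitchin representations with values in $\SL(n,R)$ are dense in $\calX(\Gamma,\SL(n,\R))$.
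\end{enumerate}
\end{Theorem}

For instance, every convex real projective structure on $\Sigma$ is a limit of structures with holonomy in $\SL(3,\Z[1/2])$, and also of structures with holonomy in $\SL(3,\Z[\sqrt2])$.

\subsection{Lattices in products}\label{subsec:lattices}
Let $K$ be a number field, $S$ a finite set of places containing the Archimedean ones, and $\calO_S$ the ring of $S$-integers. Let $\bG$ be a simply connected, absolutely almost simple $K$-group of absolute rank $r$ that splits over $K_v$ for every $v\in S$. Let $\Lambda<\bG(K)$ be an $S$-arithmetic subgroup. It is an irreducible lattice in $\prod_{v\in S}\bG(K_v)$, and it may or may not be cocompact. Given $\rho:\Gamma\to\Lambda$ we denote by $\rho_v$ its component in $\bG(K_v)$. We call $\rho$ \emph{admissible} if
\begin{enumerate}
\item[(i)] $\rho_v$ is Hitchin for every real place $v$, and
\item[(ii)] for some non-separating simple closed curve $\alpha$, the centralizer of $\rho(\alpha)$ is a torus that splits over $K_v$ for every finite place $v\in S$.
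\end{enumerate}
When $K$ has a real place and $S$ has no finite ones, (ii) follows from (i).

We fix a set $S_0\subset S$ of $k\geq1$ real places, at which we wish to approximate, and we assume that
\begin{equation}\label{eq:hyp}
\begin{gathered}
|S|\geq\max(2,rk^3),\quad\text{and}\\
\text{if }k\geq2,\text{ then }K_v\text{ is }\R\text{ or some }\Q_p\text{ for each }v\in S .
\end{gathered}
\end{equation}
For $k=1$ this reads $|S|\geq\max(2,r)$. Our main result says that admissible representations are either absent or dense.

\begin{Theorem}\label{thm:main}
Assume \eqref{eq:hyp}, and let $\rho^0:\Gamma\to\Lambda$ be admissible. For $v\in S_0$ let $\calX_v$ be the Hitchin component containing $[\rho^0_v]$. Then every non-empty open subset of $\prod_{v\in S_0}\calX_v$ contains the point $([\rho_v])_{v\in S_0}$ for some admissible $\rho:\Gamma\to\Lambda$.
\end{Theorem}

For $k=1$ and groups of type $A_2$, $C_2$ or $G_2$, the assumption \eqref{eq:hyp} only says that there are at least two factors, and it is then necessary. The next statement shows that Theorem~\ref{thm:main} applies in every type and over every field with a real place.

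\begin{Theorem}\label{thm:existence}
Let $\bG_0$ be a simply connected simple Chevalley group, and let $K$ and $S$ be as above, where $K$ has a real place. There are an inner $K$-form $\bG$ of $\bG_0$, split over $K_v$ for all $v\in S$, and an $S$-arithmetic subgroup $\Lambda<\bG(K)$ that receives admissible representations in every genus.
\end{Theorem}

\begin{Example}
Let $n\geq3$ be odd and let $K$ be totally real of degree at least $(n-1)k^3$. Choose $k$ real embeddings of $K$ and any $k$ Hitchin representations in $\SL(n,\R)$. Since $\SL(n,\Z)$ receives a Hitchin representation (see \S~\ref{sec:6}), there is a single representation in $\SL(n,\calO_K)$ whose $k$ Galois conjugates are, up to conjugation, as close as we wish to the given ones.
\end{Example}

\begin{Remark}
The density of \emph{rational} points is due to Takeuchi \cite{Tak71} for $\SL(2,\R)$ and follows from \cite{RBC96} for $\SL(n,\R)$. The work closest to ours is that of Audibert and Zshornack \cite{AZ}, who prove it for $\SL(n,\R)$, $\Sp(2m,\R)$ and $G_2$ by approximating a chain of twist flows by rational twists. We follow their strategy. They credit related ideas to forthcoming work of March\'e, Maret and Wolff on Hilbert modular groups, and we make no claim of novelty for the case $r=k=1$. Bending by units is the method of \cite{LT24,Zsh,Aud}.

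The rational points of a torus are always dense in its real points, and this is the arithmetic input of \cite{AZ}. Inside a lattice only a finitely generated group of twists is available at each step. Whether it is dense depends on the arithmetic of a torus that changes with every twist, and this is what we have to control.
\end{Remark}

\subsection{Twist flows}
A Hitchin representation can be twisted along an oriented simple closed curve $\alpha$ by any vector $H$ of a Cartan subspace $\fa$. This defines diffeomorphisms $\Tw_\alpha^H$ of the Hitchin component (see \S~\ref{sec:2}). The geometric half of Theorem~\ref{thm:main} is the following.

\begin{Theorem}\label{thm:trans}
Let $G$ be the group of real points of a simply connected split simple group. The group $\calT$ generated by the twists along non-separating simple closed curves acts transitively on $\calX(\Gamma,G)$.
\end{Theorem}

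For $\SL(n,\R)$, $\Sp(2m,\R)$ and $G_2$ this is deduced in \cite{AZ} from the infinitesimal rigidity theorem of Bridgeman, Canary and Labourie \cite{BCL20}. Our proof does not use that theorem and is the same in all types. In genus two the statement fails for $\Sp(4,\R)$, and the infinitesimal statement anticipated in \cite[\S~4]{AZ} fails for $\SL(n,\R)$, $n\geq4$ (see Remark~\ref{rem:genus2}).

\subsection{The boundary and Zariski density}
Let $\partial\calX(\Gamma,G)$ be the Weyl chamber length boundary of \cite{Par12}. It consists of the projective limits of the functions $\lambda\circ\rho$, where $\lambda$ is the Jordan projection and $[\rho]$ leaves every compact set. Since a dense subset of $\calX(\Gamma,G)$ is dense in any compactification, Theorem~\ref{thm:SL} gives at once:

\begin{Corollary}\label{cor:boundary}
Let $n$ and $R$ be as in Theorem~\ref{thm:SL}(2). Every point of $\partial\calX(\Gamma,\SL(n,\R))$ is a limit of Hitchin representations in $\SL(n,R)$. This holds in particular for every point of the positive systole subset $\Omega(\Gamma,\SL(n,\R))$ of \cite{BIPP}.
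\end{Corollary}

Coccia and Litt \cite{CL} conjecture that integral points are potentially Zariski dense in the character varieties of smooth complex varieties, for every Chevalley group. They prove this for $\SL_2$ and $\PGL_2$, and the case of curves and $\SL_n$ is the subject of \cite{OAI}. For projective curves of genus at least three we obtain it for all simply connected simple groups, in a stronger form.

\begin{Corollary}\label{cor:zariski}
Let $\bG_0$ be a simply connected simple Chevalley group of rank $r$, and let $K\subset\R$ be a number field with at least $\max(2,r)$ Archimedean places. The $\calO_K$-points of $\Hom(\Gamma,\bG_0)/\!/\bG_0$ are dense in a Hitchin component for the Euclidean topology. In particular they are Zariski dense.
\end{Corollary}

\begin{Remark}
In rank $r\geq3$ our results fall short of the statement that we expect, which is that $|S|\geq2$ suffices when $k=1$. The bound $|S|\geq r$ is used only in Proposition~\ref{prop:dense}, where it reflects what is known about logarithms of algebraic numbers. We also leave open a question suggested by \cite[\S~1.4]{BIPP} and \cite{FLSS18}: whether some Hitchin representation in $\SL(3,\Z[1/p])$ acts properly on the building of $\SL(3,\Q_p)$.
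\end{Remark}

\subsection{Outline of the paper}
In \S~\ref{sec:2} we recall the facts on generalized minors, positivity and twisting that we use. Theorem~\ref{thm:trans} is proved in \S~\ref{sec:3}: twisting along three or more disjoint curves separates the terms of a trace, and an identity of Fomin and Zelevinsky then recovers each pair of pants.

In \S~\ref{sec:4} we show that the units of a torus are dense at the places of $S_0$, provided that the torus is anisotropic over $K$ and split at all places of $S$. In \S~\ref{sec:5} we show that a well chosen twist passes these two properties from a curve to any curve meeting it once, and we deduce Theorem~\ref{thm:main}. Finally \S~\ref{sec:6} constructs the initial representations and contains the remaining proofs.

\section{Preliminaries on Hitchin representations}\label{sec:2}

In this section and the next, $\bG$ is a simply connected split simple group over $\R$ and $G=\bG(\R)$. We fix opposite Borel subgroups $B^\pm$ with common maximal torus $\bT$, and we write $\fa$ for the Lie algebra of $T=\bT(\R)$. Let $W$ be the Weyl group, $s_i$ the simple reflections, $\omega_i$ the fundamental weights, $V_i$ the fundamental representations, and $\theta_i=\sum_ja_{ji}\omega_j$ the simple roots.

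\subsection{Generalized minors}
For $\mu,\nu\in W\omega_i$ the weight spaces of $V_i$ of weights $\mu$ and $\nu$ are lines. The \emph{generalized minor} $\Delta_{\mu,\nu}(b)$ is the matrix coefficient of $b\in\bG$ from the second line to the first, normalized as in \cite{FZ99}. Thus
\[
\Delta_{\mu,\nu}(e^Hbe^{H'})=e^{\mu(H)+\nu(H')}\Delta_{\mu,\nu}(b)\qquad\text{for }H,H'\in\fa .
\]
We say that $b$ is \emph{transverse} to $\bT$ if none of its generalized minors vanishes. This means that every Borel subgroup containing $\bT$ is opposite to every Borel subgroup containing $b\bT b^{-1}$. In this form the notion makes sense for a maximal torus over any field, and it is insensitive to field extensions.

We will use three facts.
\begin{enumerate}
\item[(M1)] \cite[Theorem~1.17]{FZ99} If $us_i$ is longer than $u$ and $ws_i$ is longer than $w$, then
\[
\Delta_{u\omega_i,w\omega_i}\Delta_{us_i\omega_i,ws_i\omega_i}-\Delta_{us_i\omega_i,w\omega_i}\Delta_{u\omega_i,ws_i\omega_i}
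=\prod_{j\neq i}\Delta_{u\omega_j,w\omega_j}^{-a_{ji}} .
\]
\item[(M2)] At a transverse element the differentials of the generalized minors span the cotangent space of $G$. Indeed, $\dim G$ of them define an isomorphism from the open set where they do not vanish onto an algebraic torus \cite[Lemma~2.12]{BFZ05}.
\item[(M3)] \cite[Theorem~1.12]{FZ99} Totally positive elements, in the sense of \cite{Lus94}, are transverse.
\end{enumerate}

\subsection{Positivity}
An element $h\in G$ is \emph{loxodromic} if its Jordan projection $\lambda(h)$ lies in the open Weyl chamber. There is then $f\in G$ with $f^{-1}hf=m\,e^{\lambda(h)}$, where $m\in T$ has order at most two. We call $f$ a \emph{frame} of $h$. It is unique up to right multiplication by $T$, and the centralizer of $h$ is $f\bT f^{-1}$. The map $\lambda$ is real analytic on the open set of loxodromic elements.

Fix a hyperbolic metric on $\Sigma$, and let $\rho$ be Hitchin. By \cite[Theorems~1.13 and 1.15]{FG06}, $\rho(\gamma)$ is loxodromic for every $\gamma\neq e$, and the map $\xi$ that sends the attracting fixed point $\gamma^+\in\partial\Gamma$ to the attracting flag of $\rho(\gamma)$ is positive. For a quadruple of points in cyclic order this says that, up to an automorphism of $\bG$, its image under $\xi$ is
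\[
(B^+,\;B^-,\;u_1\cdot B^-,\;u_1u_2\cdot B^-),
\]
with $u_1,u_2$ totally positive unipotent elements of $B^+$.

\begin{Lemma}\label{lem:transverse}
Let $\eta_0,\eta_1\in\Gamma$ have disjoint axes that cross a third geodesic in the same direction, and let $f_0,f_1$ be frames of $\rho(\eta_0),\rho(\eta_1)$. Then $f_0^{-1}f_1$ is transverse to $\bT$.
\end{Lemma}

\begin{proof}
The points $\eta_0^+,\eta_0^-,\eta_1^-,\eta_1^+$ lie on the circle in this order. Write their flags as above. By \cite[Theorem~8.7]{Lus94} we have $u_2\cdot B^-=u'\cdot B^+$ for a totally positive unipotent $u'\in B^-$. Then $b=u_1u'$ is totally positive, and the four flags are $(B^+,B^-,b\cdot B^-,b\cdot B^+)$. Hence an automorphism of $\bG$ carries the pair $(f_0\bT f_0^{-1},f_1\bT f_1^{-1})$ to $(\bT,b\bT b^{-1})$, and (M3) applies.
\end{proof}

\subsection{Twisting}\label{subsec:twist}
Let $\alpha$ be an oriented non-separating simple closed geodesic, and let $\beta$ be a simple closed geodesic crossing it exactly once, positively, at the base point. Then $\Gamma$ is an HNN extension with stable letter $\beta$ of $\Gamma'=\pi_1(\Sigma\smallsetminus\alpha)$, a subgroup containing $\alpha$ and $\beta^{-1}\alpha\beta$. If $z$ commutes with $\rho(\alpha)$ we obtain a representation $\rho^z$ by setting
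\begin{equation}\label{eq:bend}
\rho^z|_{\Gamma'}=\rho|_{\Gamma'},\qquad\rho^z(\beta)=z\rho(\beta).
\end{equation}
For $\rho$ Hitchin and $H\in\fa$ we define $\Tw_\alpha^H[\rho]:=[\rho^z]$, where $z=fe^Hf^{-1}$ and $f$ is a frame of $\rho(\alpha)$. This class depends neither on $f$ nor on $\beta$.

The component $\calX(\Gamma,G)$ is a symplectic manifold with tangent space $H^1(\Gamma,\fg)$ at $[\rho]$ \cite{Gol84}. By \cite{Gol86}, $t\mapsto\Tw_\alpha^{tH}$ is, up to normalization, the Hamiltonian flow of $[\rho]\mapsto\langle H,\lambda(\rho(\alpha))\rangle$.

Twists along disjoint curves commute, and they act on a transverse curve as follows. Let $\alpha_1,\dots,\alpha_m$ be disjoint non-separating simple closed geodesics, and let $\gamma$ be a closed geodesic crossing each of them once, positively, and in this order. Let $\eta_1,\dots,\eta_m\in\Gamma$ be conjugates of the $\alpha_j$ whose axes are met consecutively by the axis of $\gamma$. Choose frames $f_j$ of $\rho(\eta_j)$, and put
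\[
f_{m+1}:=\rho(\gamma)f_1,\qquad b_j:=f_j^{-1}f_{j+1}.
\]
After applying $\Tw_{\alpha_1}^{H_1}\cdots\Tw_{\alpha_m}^{H_m}$, the holonomy of $\gamma$ is conjugate to $z_1\cdots z_m\rho(\gamma)$ with $z_j=f_je^{H_j}f_j^{-1}$, and hence to
\begin{equation}\label{eq:holonomy}
e^{H_1}b_1\,e^{H_2}b_2\cdots e^{H_m}b_m .
\end{equation}
By Lemma~\ref{lem:transverse} all the $b_j$ are transverse to $\bT$.

\section{Transitivity of twist flows}\label{sec:3}

This section proves Theorem~\ref{thm:trans}. We first recognize the tangent space to a double coset $TbT$ in terms of minors. A dot denotes the derivative at $t=0$.

\begin{Lemma}\label{lem:minors}
Let $b(t)$ be a smooth path of transverse elements. Assume that there are functions $p,q$ on $\bigsqcup_iW\omega_i$ such that
\[
\tfrac{d}{dt}\big|_{t=0}\log|\Delta_{\mu,\nu}(b(t))|=p(\mu)+q(\nu)
\]
for all $i$ and all $\mu,\nu\in W\omega_i$. Then $\dot b=Hb+bH'$ for some $H,H'\in\fa$.
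\end{Lemma}

\begin{proof}
For $u\in W$ set
\[
P_i(u):=p(u\omega_i)+p(us_i\omega_i)+\sum_{j\neq i}a_{ji}\,p(u\omega_j),
\]
and define $Q_i$ in the same way from $q$. The two products on the left of (M1) have the same logarithmic derivative. Their difference is non-zero, so it has this logarithmic derivative too. Comparing with the right hand side we get $P_i(u)+Q_i(w)=0$. Since $P_i(us_i)=P_i(u)$ and $Q_i(ws_i)=Q_i(w)$, this holds for all $u,w\in W$. Hence $P_i=-Q_i$ is a constant.

We are free to add a constant $c_j$ to $p$ on $W\omega_j$ and to subtract it from $q$. This adds $\sum_ja_{ji}c_j$ to $P_i$. As the Cartan matrix is invertible, we may assume that $P_i=Q_i=0$ for all $i$.

Let $H\in\fa$ be defined by $\omega_i(H)=p(\omega_i)$. Since $\omega_i+s_i\omega_i+\sum_{j\neq i}a_{ji}\omega_j=0$, the function $\mu\mapsto\mu(H)$ also satisfies the equations $P_i=0$. These equations determine a function from its values at the $\omega_i$, by induction on the length of $u$. So $p(\mu)=\mu(H)$ for all $\mu$, and similarly $q(\nu)=\nu(H')$ for some $H'$. The vector $\dot b-Hb-bH'$ is now annihilated by the differentials of all generalized minors, and it vanishes by (M2).
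\end{proof}

\begin{Proposition}\label{prop:span}
Let $u$ be a tangent vector to $\calX(\Gamma,G)$ at $[\rho]$. Assume that for every $\phi\in\calT$ and every non-separating simple closed curve $\gamma$, the function $[\rho']\mapsto\lambda(\phi(\rho')(\gamma))$ has zero derivative along $u$. Then $u=0$.
\end{Proposition}

\begin{proof}
Choose a pants decomposition whose dual graph is a cycle of length $2g-2$ together with the edges joining opposite vertices. As $g\geq3$, this graph is $2$-connected and has no loops or multiple edges. Hence any two edges with a common vertex lie on an embedded cycle of length $m\geq3$. Given such a cycle, let $\alpha_1,\dots,\alpha_m$ be the corresponding pants curves. There is a simple closed geodesic $\gamma$ crossing each of them once, in this order, and missing the other pants curves. In particular $\gamma$ and all pants curves are non-separating.

Let $\rho_t$ be a smooth path of representations tangent to $u$. We use the notation of \eqref{eq:holonomy}, with frames depending smoothly on $t$. On loxodromic elements the character of $V_i$ is locally a function of $\lambda$. So for all $H_1,\dots,H_m\in\fa$ the function
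\[
\tr_{V_i}\big(e^{H_1}b_1(t)\cdots e^{H_m}b_m(t)\big)=\sum_{\mu_1,\dots,\mu_m}c_{\mu_1,\dots,\mu_m}(t)\,e^{\mu_1(H_1)+\dots+\mu_m(H_m)}
\]
has zero derivative at $t=0$, where the $\mu_j$ run over the weights of $V_i$. Distinct exponentials are linearly independent, and therefore
\begin{equation}\label{eq:cdot}
\dot c_{\mu_1,\dots,\mu_m}=0 .
\end{equation}
If all $\mu_j$ lie in $W\omega_i$, then up to a non-zero constant
\[
c_{\mu_1,\dots,\mu_m}=\Delta_{\mu_1,\mu_2}(b_1)\,\Delta_{\mu_2,\mu_3}(b_2)\cdots\Delta_{\mu_m,\mu_1}(b_m)\neq0 .
\]
Take $\mu_3=\dots=\mu_m=\omega_i$. Because $m\geq3$, only the first factor depends on both $\mu_1$ and $\mu_2$. Taking logarithmic derivatives, we see from \eqref{eq:cdot} that $b_1(t)$ satisfies the hypothesis of Lemma~\ref{lem:minors}.

After multiplying $f_1(t)$ and $f_2(t)$ on the right by suitable paths in $T$, we may thus assume that $\dot b_1=0$. The Jordan projections of $\rho_t(\eta_1)$ and $\rho_t(\eta_2)$ have zero derivative by hypothesis. It follows that $f_1(t)^{-1}\rho_t(\eta_j)f_1(t)$ has zero derivative for $j=1,2$. Now $\gamma$ crosses the pair of pants $P$ between $\alpha_1$ and $\alpha_2$ in a simple arc, so $\eta_1$ and $\eta_2$ generate $\pi_1(P)$. Hence $u$ restricts to zero in $H^1(\pi_1(P),\fg)$. By varying the cycle we obtain this for every pair of pants of the decomposition.

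The invariants in $\fg$ of each pants curve form a conjugate of $\fa$. By the Mayer--Vietoris sequence, $u$ is therefore tangent to a path $t\mapsto\prod_\alpha\Tw_\alpha^{tZ_\alpha}[\rho]$, where $\alpha$ runs over the pants curves and $Z_\alpha\in\fa$. Given a cycle as above, write $Z_j$ for the vector attached to the oriented curve $\alpha_j$. Along this path $c_{\mu_1,\dots,\mu_m}$ gets multiplied by $e^{t\sum_j\mu_j(Z_j)}$, so that \eqref{eq:cdot} gives $\sum_j\mu_j(Z_j)=0$ for all $\mu_j\in W\omega_i$. Changing one $\mu_j$ from $\omega_i$ to $s_i\omega_i$ shows that $\theta_i(Z_j)=0$ for every $i$. Thus all $Z_\alpha$ vanish, and $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:trans}]
The elements of $\calT$ are symplectic. Hence $\phi^{-1}\Tw_\gamma^{tH}\phi$ is the Hamiltonian flow of $[\rho]\mapsto\langle H,\lambda(\phi(\rho)(\gamma))\rangle$. By Proposition~\ref{prop:span} the differentials of these functions span every cotangent space, so the generators of these flows span every tangent space. By the inverse function theorem all orbits of $\calT$ are open. As $\calX(\Gamma,G)$ is connected, there is only one.
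\end{proof}

\begin{Remark}\label{rem:genus2}
Suppose that $\Sigma$ has genus two, and let $\iota$ be the hyperelliptic involution. It fixes the Fuchsian locus pointwise and preserves every unoriented simple closed curve. On self-dual representations in $\SL(n,\R)$ we have $\lambda(\rho(\gamma^{-1}))=\lambda(\rho(\gamma))$, so there the Jordan projections of all simple closed curves are $\iota$-invariant functions. For $n\geq4$, the tangent space to the self-dual locus at a Fuchsian point contains the space of holomorphic quartic differentials. On the curve $y^2=f(x)$ this space contains $dx^4/y^3$, which is anti-invariant under $\iota$. This tangent vector is thus annihilated by the differential of every class function of every simple closed curve. So \cite[Question~2]{AZ} has a negative answer for these Hitchin components. For $\Sp(4,\R)$ the same argument shows that all twist flows commute with $\iota$. They preserve its fixed locus, which is a proper subset, and so they do not act transitively.
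\end{Remark}

\section{Units of tori}\label{sec:4}

We return to the setting of \S~\ref{subsec:lattices} and assume \eqref{eq:hyp}. Our objective here is to determine when the twists available inside $\Lambda$ are dense among all twists.

Let $\bT<\bG$ be a maximal $K$-torus that splits over $K_v$ for all $v\in S$. Let
\[
U:=\{z\in\Lambda\cap\bT(K):\ z\in\bT(K_v)^\circ\text{ for every real place }v\}.
\]
This is an $S$-arithmetic subgroup of $\bT(K)$, and it is finitely generated. For $v\in S$ let $X_v$ be the character group of $\bT$ over $K_v$, let $\fa_v=\Hom(X_v,\R)$, and define $\Log_v:U\to\fa_v$ by $\Log_v(z)(\chi)=\log|\chi(z)|_v$, using normalized absolute values. These maps combine to give
\[
\Log:U\to\fa_S:=\bigoplus_{v\in S}\fa_v,\qquad\Log_0:U\to\fa_0:=\bigoplus_{v\in S_0}\fa_v .
\]
By Dirichlet's unit theorem for tori \cite[\S~5.4]{PR94}, $\Log$ has finite kernel and its image is a lattice in
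\begin{equation}\label{eq:dirichlet}
\Big\{(x_v)\in\fa_S:\ \sum_{v\in S}x_v(\chi)=0\text{ for every character }\chi\text{ defined over }K\Big\}.
\end{equation}
This subspace projects onto the sum of any proper subset of the $\fa_v$. It is all of $\fa_S$ if $\bT$ is \emph{anisotropic}, that is, has no non-trivial character defined over $K$.

Let $\mathcal L=\{x\in\C:\ e^x\text{ is algebraic}\}$. We will use the following result of Waldschmidt, which for $d=2$ is the six exponentials theorem. Its relevance to density questions in tori is well known, see for instance \cite{Roy92}.

\begin{Theorem}[{\cite{Wal81}, \cite[\S~11.5]{Wal00}}]\label{thm:wal}
Let $V\subset\C^d$ be a vector subspace with $V\cap\Q^d=\{0\}$. Then $\dim_\Q(V\cap\mathcal L^d)\leq d(d-1)$.
\end{Theorem}

\begin{Proposition}\label{prop:dense}
If $\bT$ is anisotropic, then $\Log_0(U)$ is dense in $\fa_0$.
\end{Proposition}

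\begin{proof}
Otherwise there is a non-zero linear form on $\fa_0$ taking integer values on $\Log_0(U)$. We can write it as $\sum_{i=1}^dt_i\chi_i$, where the $\chi_i=(\chi_{i,v})_{v\in S_0}\in\bigoplus_{v\in S_0}X_v$ are linearly independent and the $t_i\in\R$ are linearly independent over $\Q$. Here $1\leq d\leq kr$. For $z\in U$, the number $\chi_i(z):=\prod_{v\in S_0}\chi_{i,v}(z)$ is real, positive and algebraic. Define
\[
L:U\to\mathcal L^d,\qquad L(z)=(\log\chi_1(z),\dots,\log\chi_d(z)).
\]
The hyperplane $V=\{\sum t_ix_i=0\}$ contains no non-zero rational vector, and $L(U)/(L(U)\cap V)$ embeds in $\Z$. By Theorem~\ref{thm:wal},
\begin{equation}\label{eq:upper}
\rank L(U)\leq d(d-1)+1 .
\end{equation}

We now bound this rank from below. Since $\Log(U)$ is a lattice in $\fa_S$, it equals the number of independent linear forms on $\fa_S$ that vanish on $\Log(\ker L)$. Choose $v_0\in S_0$ such that $\chi_{1,v_0},\dots,\chi_{d,v_0}$ span a space of dimension $e\geq d/k$. We regard the elements of $S_0$ as embeddings of $K$ into a number field $E\subset\R$ over which all the $\chi_{i,v}$ are defined.

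Let $w\in S$. Choose an embedding $\tau:E\to\overline{K_w}$ such that $\tau\circ v_0$ is the natural embedding of $K$. For $z\in\ker L$ we have $\chi_i(z)=1$, and therefore
\begin{equation}\label{eq:forms}
\sum_{v\in S_0}\log\big|\tau(\chi_{i,v}(z))\big|=0,\qquad i=1,\dots,d .
\end{equation}
The $k$ embeddings $\tau\circ v$ are distinct, and each induces a place of $K$. If this place is not in $S$, then $U$ is bounded there and the corresponding term of \eqref{eq:forms} is zero. If it is a place $w'\in S$, the term is a positive multiple of the value of $\Log_{w'}(z)$ on the character $\tau\chi_{i,v}\in X_{w'}$. Only $\tau\circ v_0$ induces $w$. This is clear if $k=1$, and for $k\geq2$ it holds because a place of local degree one is induced by a single embedding. So \eqref{eq:forms} provides $e$ linear forms vanishing on $\Log(\ker L)$, whose restrictions to $\fa_w$ are independent, and which together involve at most $k$ summands of $\fa_S$.

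Choose places $w_1,w_2,\dots\in S$ one after the other, each corresponding to a summand not involved in the forms attached to the previous ones. We can make $N\geq|S|/k$ such choices. The $Ne$ forms obtained are block triangular, hence independent. Thus
\[
\rank L(U)\geq Ne\geq\frac{|S|\,d}{k^2}\geq krd\geq d^2 .
\]
For $d\geq2$ this contradicts \eqref{eq:upper}. For $d=1$ we use instead that $N\geq2$, which also follows from \eqref{eq:hyp}.
\end{proof}

We will need units that are, in addition, far from the walls at the finite places. For $C>0$ let $U_C$ be the set of $z\in U$ such that $\big|\log|\theta(z)|_v\big|>C$ for every finite $v\in S$ and every root $\theta\in X_v$. If $S$ has no finite places, then $U_C=U$.

\begin{Lemma}\label{lem:regular}
For every $C>0$:
\begin{enumerate}
\item $U_C$ is Zariski dense in $\bT$;
\item if $\bT$ is anisotropic, $\Log_0(U_C)$ is dense in $\fa_0$.
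\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Since $|S|\geq2$, it follows from \eqref{eq:dirichlet} that $\Log_v(U)$ spans $\fa_v$ for each $v$. So no non-trivial character is trivial on $U$, and $U$ is Zariski dense. Likewise the image of $U$ spans the sum of the $\fa_v$ over the finite places. Hence there is $z_0\in U$ with $\Log_v(z_0)$ regular for all finite $v\in S$. Given $z\in U$, there is $j_0\geq1$ such that $z_0^jz\in U_C$ for all $j\geq j_0$. The Zariski closure of the semigroup $\{z_0^j:j\geq j_0\}$ is a group. So $z$ lies in the Zariski closure of $U_C$.

(2) Let $x\in\fa_S$ have regular components at the finite places and zero components at the others. As $\fa_S/\Log(U)$ is a compact torus, there are $t_j\to\infty$ and $z_j\in U$ with $\Log(z_j)-t_jx\to0$. For any $z\in U$ we then have $zz_j\in U_C$ for large $j$, and $\Log_0(zz_j)\to\Log_0(z)$. Now apply Proposition~\ref{prop:dense}.
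\end{proof}

\section{Twisting inside a lattice}\label{sec:5}

In this section we prove Theorem~\ref{thm:main}. Let $\rho:\Gamma\to\Lambda$ be Hitchin at every real place, and let $\alpha$ be a non-separating simple closed curve. The centralizer of $\rho(\alpha)$ is a maximal $K$-torus of $\bG$, split at all Archimedean places. We say that $\alpha$ is \emph{split} for $\rho$ if this torus splits at every place of $S$, and \emph{good} for $\rho$ if it is moreover anisotropic over $K$.

A twist along $\alpha$ changes the torus of every curve that crosses $\alpha$. The two lemmas below give control on the new torus, first at the finite places and then over $K$.

\begin{Lemma}\label{lem:split}
Let $F$ be a non-Archimedean local field of characteristic zero over which $\bG$ and its maximal torus $\bT$ are split, and let $b\in\bG(F)$ be transverse to $\bT$. There is $C>0$ with the following property. If $z\in\bT(F)$ satisfies $\big|\log|\theta(z)|\big|>C$ for all roots $\theta$, and the centralizer of $zb$ is a maximal torus $\bT'$, then $\bT'$ is split over $F$.
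\end{Lemma}

\begin{proof}
There are finitely many positive systems, so we may fix one and assume that $\log|\theta(z)|>C$ for all positive roots. Let $\pi_i$ be the projection of $V_i$ onto its highest weight line. As $C\to\infty$, the operator $\omega_i(z)^{-1}zb$ on $V_i$ tends to $\pi_ib$, uniformly in $z$. The latter has rank one and trace $\Delta_{\omega_i,\omega_i}(b)\neq0$. So for large $C$ the element $zb$ has, on each $V_i$, exactly one eigenvalue of maximal absolute value, counted with multiplicity.

Consider the linear form $x(\chi)=\log|\chi(zb)|$ on the group of characters of $\bT'$ over $\overline F$. It is invariant under the Galois group of $F$. Choose a positive system for $\bT'$ that makes $x$ dominant. Since $\omega_i$ and $\omega_i-\theta_i$ are weights of $V_i$, the previous paragraph shows that $x(\theta_i)>0$ for all $i$. As $\bG$ is split, the Galois group acts on the characters of $\bT'$ through the Weyl group. It fixes the regular vector $x$, so it acts trivially.
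\end{proof}

For the second lemma we use Laurent's theorem \cite{Lau84}: if $Y$ is a closed subvariety of a complex algebraic torus and $D$ is a finitely generated subgroup of that torus, then the Zariski closure of $Y\cap D$ is a finite union of cosets of subtori.

\begin{Lemma}\label{lem:aniso}
Let $\alpha$ be split for $\rho$, let $\bT$ be the centralizer of $\rho(\alpha)$, and let $U<\bT(K)$ be as in \S~\ref{sec:4}. Let $\beta$ be as in \S~\ref{subsec:twist} and put $b=\rho(\beta)$. There is a proper Zariski closed subset $Z\subset\bT$ such that the centralizer of $zb$ is anisotropic for every $z\in U\smallsetminus Z$.
\end{Lemma}

\begin{proof}
Embed $K$ in $\R\subset\C$ by a place of $S_0$, and use $\bT$ as the reference torus of \S~\ref{sec:2}. For $H\in\fa$ the element $e^Hb$ is the holonomy of $\beta$ in a Hitchin representation, so it is loxodromic. By Lemma~\ref{lem:transverse}, applied to $\alpha$ and $\beta\alpha\beta^{-1}$, the element $b$ is transverse to $\bT$.

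Let $H$ be regular and let $H^+$ be the dominant vector in its $W$-orbit. There is a unique weight $\mu$ of $V_i$ maximizing $\mu(H)$; it lies in $W\omega_i$ and $\mu(H)=\omega_i(H^+)$. As $t\to\infty$, the trace of $e^{tH}b$ on $V_i$ is asymptotic to $\Delta_{\mu,\mu}(b)e^{t\mu(H)}$, while its norm is $O(e^{t\mu(H)})$. Hence
\begin{equation}\label{eq:asymp}
\lim_{t\to\infty}\tfrac1t\,\lambda(e^{tH}b)=H^+ .
\end{equation}

The automorphism group of the root system has finitely many subgroups. For each one that fixes a non-zero character of $\bT$ choose such a character, and let $\Xi$ be the resulting finite set. For $\chi\in\Xi$, the coefficients of the polynomial $\prod_{w\in W}(x-w\chi)$ are $W$-invariant functions on $\bT$, so they extend to regular class functions on $\bG$. We obtain a function $P_\chi(x,h)$ of $x\in\C$ and $h\in\bG(\C)$, and a closed subvariety
\[
Y_\chi:=\{(z,x)\in\bT(\C)\times\C^\times:\ P_\chi(x,zb)=0\},
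\]
whose projection to $\bT(\C)$ has finite fibers.

Let $z\in U$, and suppose that the centralizer $\bT'$ of $zb$ is not anisotropic. The Galois group of $K$ acts on the characters of $\bT'$ by automorphisms of the root system. So $\bT'$ has a character defined over $K$ that corresponds to some $\chi\in\Xi$ under a conjugation of $\bT'$ to $\bT$ over $\C$. Its value $x$ at $zb$ lies in $\calO_S^\times$, because $zb\in\Lambda$ generates a group that is bounded at all places outside $S$. Thus $(z,x)\in Y_\chi\cap(U\times\calO_S^\times)$. By Laurent's theorem it suffices to show that no coset of a subtorus contained in $Y_\chi$ projects onto $\bT(\C)$.

Such a coset would satisfy an equation $x^N=c\,\nu(z)$, with $N\geq1$, $c\in\C^\times$ and $\nu$ a character of $\bT$. Taking absolute values, we would get for every $H\in\fa$ some $w\in W$ with
\[
N\,(w\chi)\big(\lambda(e^Hb)\big)=\log|c|+\nu(H).
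\]
Both sides are real analytic in $H$, so one $w$ works for all $H$. By \eqref{eq:asymp}, $N(w\chi)(H^+)=\nu(H)$ for all regular $H$. The left hand side is $W$-invariant, so $\nu=0$. Then $w\chi$ vanishes on the Weyl chamber, which contradicts $\chi\neq0$.
\end{proof}

Write $\calX=\prod_{v\in S_0}\calX_v$, and $[\rho]=([\rho_v])_{v\in S_0}$. For each curve $\alpha$ the group $\fa^k$ acts on $\calX$ by twisting the $k$ factors along $\alpha$ independently. We refer to its orbits as \emph{$\alpha$-orbits}.

\begin{Proposition}\label{prop:pass}
Let $\rho:\Gamma\to\Lambda$ be Hitchin at every real place, with $[\rho]\in\calX$, and let $\alpha,\beta$ be simple closed geodesics meeting exactly once.
\begin{enumerate}
\item If $\alpha$ is split for $\rho$, there is an admissible $\rho':\Gamma\to\Lambda$ for which $\beta$ is good, and such that $[\rho']$ lies in the $\alpha$-orbit of $[\rho]$.
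\item If $\alpha$ is good for $\rho$, the classes of such $\rho'$ are dense in this orbit.
\end{enumerate}
\end{Proposition}

\begin{proof}
Let $\bT$, $U$, $b$ and $Z$ be as in Lemma~\ref{lem:aniso}. For $z\in U$ the representation $\rho^z$ of \eqref{eq:bend} takes values in $\Lambda$. At a real place $v$ it is the twist of $\rho_v$ along $\alpha$ by the vector $\Log_v(z)$, where $\fa_v$ is identified with $\fa$ by a frame. So $\rho^z$ is Hitchin at every real place, and $[\rho^z]$ is the point of the $\alpha$-orbit with parameter $\Log_0(z)$.

We have seen that $b$ is transverse to $\bT$ over a real completion of $K$, so the same holds over every completion. Let $C$ be a constant that works in Lemma~\ref{lem:split} for all finite places of $S$. By Lemmas~\ref{lem:split} and \ref{lem:aniso}, $\beta$ is good for $\rho^z$ whenever $z\in U_C\smallsetminus Z$. This set is non-empty by Lemma~\ref{lem:regular}(1), which proves (1). For $v\in S_0$, the set $Z$ meets $\bT(K_v)^\circ$ in a closed nowhere dense subset. So (2) follows from Lemma~\ref{lem:regular}(2).
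\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a non-separating simple closed curve $\alpha$, let $\mathcal C_\alpha\subset\calX$ be the closure of the set of points $[\rho]\in\calX$ such that $\rho:\Gamma\to\Lambda$ is admissible and $\alpha$ is good for $\rho$.

Let $\beta$ meet $\alpha$ once. By Proposition~\ref{prop:pass}(2) and the continuity of twists, $\mathcal C_\beta$ contains the $\alpha$-orbit of every point of $\mathcal C_\alpha$. Exchanging $\alpha$ and $\beta$, we conclude that $\mathcal C_\alpha=\mathcal C_\beta$ and that this set is a union of $\alpha$-orbits. Any two non-separating simple closed curves are joined by a chain in which consecutive curves meet once \cite[Lemma~4.5]{FM12}. Hence $\mathcal C_\alpha$ is a set $\mathcal C$ independent of $\alpha$, and $\mathcal C$ is invariant under $\calT^k$.

Proposition~\ref{prop:pass}(1), applied to $\rho^0$, shows that $\mathcal C$ is not empty. By Theorem~\ref{thm:trans} the group $\calT^k$ is transitive on $\calX$, and so $\mathcal C=\calX$.
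\end{proof}

\section{A family of surface groups and applications}\label{sec:6}

It remains to produce one admissible representation. We use reflection groups depending on a unit, as Cosac and D\'oria do in \cite{CD} with other polygons. Choosing the unit large at the finite places will give condition (ii).

Let $s\in\calO_S^\times$ be positive at all real places and satisfy $|s|_v>1$ for all finite $v\in S$. Such a unit exists since the class group is finite. Consider on $K^4$ the quadratic form
\[
q(x)=\sum_{i\in\Z/4}(x_i^2-x_ix_{i+1})-(2+s)\,x_1x_3-(2+4s^{-1})\,x_2x_4 ,
\]
whose coefficients lie in $\calO_S$. The matrix of $2q$ has the eigenvectors $e_1-e_3$ and $e_2-e_4$, with eigenvalues $4+s$ and $4+4s^{-1}$. On the span of $e_1+e_3$ and $e_2+e_4$ it acts by
\[
\begin{pmatrix}-s&-2\\-2&-4s^{-1}\end{pmatrix},
\]
which has determinant zero. So $q$ descends to a non-degenerate form on a three-dimensional quotient $Q$ of $K^4$, of signature $(2,1)$ at every real place. Let $n_i\in Q$ be the image of $e_i$, and let $\bH=\Spin(Q)$, a $K$-form of $\SL_2$. In the Clifford algebra of $Q$ we have $n_i^2=1$, and we let $\widetilde\Delta<\bH(K)$ be the group generated by $-1$ and the products $n_in_j$.

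\begin{Lemma}\label{lem:base}
The group $\widetilde\Delta$ is bounded at every place outside $S$. In every genus there is a representation $\sigma:\Gamma\to\widetilde\Delta$ such that:
\begin{enumerate}
\item $\sigma$ is discrete and faithful in $\bH(K_v)\cong\SL(2,\R)$ for every real $v$;
\item for some non-separating simple closed curve $\alpha$, the centralizer of $\sigma(\alpha)$ in $\bH$ is a torus that splits at every finite $v\in S$.
\end{enumerate}
In particular $\bH$ splits over $K_v$ for all $v\in S$.
\end{Lemma}

\begin{proof}
Since $n_in_j+n_jn_i\in\calO_S$, the $\calO_S$-algebra generated by the $n_i$ is a finitely generated module. This gives the first assertion.

At a real place, the $n_i$ are the unit normals to the sides of a compact hyperbolic quadrilateral with all angles $\pi/3$ \cite[Theorem~2.1]{Vin85}. So $\Delta=\widetilde\Delta/\{\pm1\}$ is the orientation preserving subgroup of the corresponding reflection group. It uniformizes the double of the quadrilateral, a sphere with four cone points of order three, and it is generated by the rotations $c_i=\pm n_in_{i+1}$.

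The homomorphism $\Delta\to\Z/3$ sending $c_i$ to $(-1)^i$ has torsion-free kernel, which is the fundamental group of a surface of genus two. The element $c_1c_2=\pm n_1n_3$ lies in the kernel. It represents the double of the common perpendicular of the first and third sides, a simple closed geodesic with two cone points on each side. The preimage of each side is a pair of pants, so the three lifts of this geodesic are non-separating. The cyclic cover of degree $g-1$ dual to one of them has genus $g$, and it contains a non-separating simple closed curve $\alpha$ represented by $\pm n_1n_3$. Closed Fuchsian surface groups lift to $\SL(2,\R)$, so we obtain $\sigma:\Gamma\to\widetilde\Delta$ satisfying (1).

Finally $n_1n_3+(n_1n_3)^{-1}=-(2+s)$, and $|2+s|_v>1$ for every finite $v\in S$. The two eigenvalues of $n_1n_3$ thus have different absolute values, so they lie in $K_v$. This gives (2).
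\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:existence}]
Let $\varphi_0:\SL_2\to\bG_0$ be a principal homomorphism defined over $\Q$. It induces a homomorphism from $\PGL_2$ to the adjoint group of $\bG_0$. The group $\bH$ is the twist of $\SL_2$ by a Galois cocycle with values in $\PGL_2$. Twisting $\bG_0$ by the image of this cocycle, we obtain an inner form $\bG$ and a $K$-homomorphism $\varphi:\bH\to\bG$. For $v\in S$ the cocycle is trivial over $K_v$, so that $\varphi$ is isomorphic to $\varphi_0$ over $K_v$.

The group $\varphi(\widetilde\Delta)$ is finitely generated and bounded at all places outside $S$. It therefore preserves an $\calO_S$-lattice in a faithful $K$-representation of $\bG$. Let $\Lambda$ be the stabilizer of this lattice in $\bG(K)$. By Lemma~\ref{lem:base}(1), $\varphi\circ\sigma$ is Hitchin at all real places. At a finite place $v\in S$, the element $\sigma(\alpha)$ is conjugate in $\SL(2,K_v)$ to a diagonal matrix of infinite order. The centralizer of its image under $\varphi_0$ is a split maximal torus. So $\varphi\circ\sigma$ is admissible.
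\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:SL}]
(2) Apply the preceding construction to $\bG_0=\SL_n$, with $K=\Q$ and $\calO_S=\Z[1/N]$, for any $N\geq1$. As $n$ is odd, $\varphi_0$ factors through $\PGL_2$, and the cocycle defining $\bG$ lifts to $\SL_n$. By Hilbert's Theorem~90 it is trivial, so $\bG\cong\SL_n$. Every $\Z[1/N]$-lattice in $\Q^n$ is free, and we obtain an admissible representation in $\SL(n,\Z[1/N])$. If $N$ has at least $n-2$ prime factors, then $|S|\geq n-1=r$ and Theorem~\ref{thm:main} applies with $k=1$.

For $N=1$ we obtain a Hitchin representation in $\SL(n,\Z)$. If $R$ is an order in $K$, this is an admissible representation in the arithmetic group $\SL(n,R)$, with $S$ the set of Archimedean places of $K$. So Theorem~\ref{thm:main} applies again.

(1) Suppose that $R\neq\Z$. If $R\subset\Q$, then $R$ contains some $\Z[1/p]$. Otherwise $R$ contains an irrational algebraic integer, and hence an order in a real number field with at least two Archimedean places. In both cases (2) gives density. On the other hand, finitely many traces separate the points of $\calX(\Gamma,\SL(3,\R))$. So the representations in $\SL(3,\Z)$ form a closed discrete subset.
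\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:zariski}]
Let $S$ be the set of Archimedean places of $K$, and let $\bG$ and $\Lambda$ be given by Theorem~\ref{thm:existence}. Since $\bG$ is an inner form, each $\rho:\Gamma\to\Lambda$ defines a $K$-point of $\Hom(\Gamma,\bG_0)/\!/\bG_0$. At a finite place $v$ the image of $\rho$ is bounded. After a finite extension of $K_v$ it can therefore be conjugated into the group of integral points of $\bG_0$ \cite[Proposition~8]{Ser96}. So every invariant function defined over $\Z$ takes at $\rho$ a value in $\calO_K$, and the first assertion follows from Theorem~\ref{thm:main}. The complex character variety of a simply connected group is irreducible \cite{Li93}, and a Hitchin component is open in its smooth real locus. This gives the second assertion.
\end{proof}

\end{document}
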